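# A quartic threefold with quotient singularities that is not a global quotient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fulton asked whether every variety with quotient singularities is the quotient of a smooth variety by a finite group. We show that the answer is no. The quartic threefold $w^4=\operatorname{Disc}(f)$, where $f$ is a binary cubic, is a counterexample. There are also Calabi–Yau and canonically polarized counterexamples, and projective counterexamples in every dimension at least 3. In the other direction, the answer is yes for all complex surfaces, and for quasi-projective complex varieties of dimension at most 6 with isolated singularities.

## 1. Introduction

Varieties are irreducible, separated and defined over $\mathbb C$. A variety has *quotient singularities* if it is analytically locally the quotient of a manifold by a finite group. It is a *global quotient* if it is isomorphic to $Y/\Gamma$, with $Y$ a smooth variety and $\Gamma$ a finite group. The map $Y\to Y/\Gamma$ is allowed to ramify along divisors.

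**Question** (Fulton; see [GS, Question 1.1]). Is every variety with quotient singularities a global quotient?

### Previous results

Let $X$ have quotient singularities.

- Edidin, Hassett, Kresch and Vistoli [EHKV] proved that $X$ is the quotient of a smooth variety by a linear algebraic group.
- Kresch and Vistoli [KV] proved that, if $X$ is quasi-projective, there is a finite surjection from a smooth variety to $X$. It need not be Galois.
- Zariski locally, $X$ is a global quotient; see [Kr, §5].
- Geraschenko and Satriano [GS] answered the question positively for quasi-projective quotients of smooth varieties by tori acting with finite stabilizers. They also showed that $\mathbb P^2/A_5$ is not a quotient of a smooth variety by a finite *abelian* group.

To my knowledge the question itself has remained open, and I know of no published answer even for surfaces.

### New results

Let
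$$D=b^2c^2-4ac^3-4b^3d-27a^2d^2+18abcd$$
be the discriminant of the binary cubic $a\xi^3+b\xi^2\eta+c\xi\eta^2+d\eta^3$. For $k\ge1$, let $h_k$ be a general form of degree $k$ in $a,b,c,d$. Put
$$Q=\{w^4=D\}\subset\mathbb P^4,\qquad Q_k=\{w^4=D,\ z^k=h_k\}\subset\mathbb P^5 .$$
Thus $Q_1\cong Q$.

**Theorem A.** *Each $Q_k$ is a projective threefold with quotient singularities. Its singular locus is a smooth curve, along which $Q_k$ is locally the product of a disc and the $E_6$ surface singularity. No $Q_k$ is a global quotient. Neither is $Q_k\times Z$, for any smooth variety $Z$.*

By adjunction, $\omega_{Q_k}=\mathcal O(k-2)$. So $Q$ is Fano, $Q_2$ is Calabi–Yau, and $Q_k$ is canonically polarized for $k\geq3$. Since $Q$ is defined over $\mathbb Q$, the Lefschetz principle makes it a counterexample over every algebraically closed field of characteristic zero.

A *Galois cover* of a normal variety $X$ is a finite morphism $\pi\colon Y\to X=Y/\Gamma$, where $Y$ is a normal variety and $\Gamma$ is a finite group acting faithfully. So $X$ is a global quotient exactly when it has a smooth Galois cover.

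**Theorem B.** *Every quasi-projective variety $X$ of dimension $n$ with quotient singularities has a Galois cover $Y\to X$ with*
$$\dim\operatorname{Sing}Y\le\max\{\dim\operatorname{Sing}X-1,\ n-7\}.$$
*Here a set of negative dimension is empty. In particular, if $n\le6$ and the singularities of $X$ are isolated, then $X$ is a global quotient.*

**Corollary C.** *Fulton's question has a positive answer for all complex varieties of dimension $n$ if and only if $n\le2$.*

Theorem B always gives a Galois cover with $\dim \operatorname{Sing}Y\le n-3$. We will see that this is optimal for $Q\times\mathbb P^{n-3}$.

### Method

Our local picture resembles one in Ou's construction of orbifold modifications [Ou, §6], developed further in [KO]. Consider a codimension two stratum with transversal singularity $\mathbb C^2/G$. After suitable blow-ups, Ou finds punctured neighbourhoods of the stratum with fundamental group $G\times\mathbb Z^r$. The factor $G$ is characteristic in this group. Covers defined in terms of it are therefore independent of charts, and they glue along the stratum [Ou, Lemmas 6.4, 6.5 and Proposition 6.7].

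Here a similar product structure gives an obstruction. If $G$ is of type $E$, a smooth Galois cover automatically has such a product structure (§4). The local copies of $G$ in the Galois group then glue along the preimage of the stratum. When this preimage is connected, they form a single normal subgroup. Its centralizer yields a nonabelian étale cover of the smooth locus (§3). The quartic $Q$ has no such cover (§5).

Connectedness is supplied by the Fulton–Hansen theorem, used much as in Fulton's work on nodal curves [Fu]. The local argument in §4 adapts Blichfeldt's "60° theorem" [Bl].

Theorem B is proved in §6. It uses projective bundles on the orbifold, as in [KV], and level structures, as in the construction of smooth covers of moduli spaces of curves [Lo].

## 2. Standard facts

A *reflection* is a linear automorphism of finite order whose fixed space is a hyperplane. A finite linear group is *small* if it contains no reflection. A finite group acting on a complex manifold can be linearized near a fixed point [Ca].

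**(F1) Chevalley–Shephard–Todd and Prill** [Pr]. Let $\Lambda\subset \mathrm{GL}_n(\mathbb C)$ be finite, and let $W$ be the subgroup generated by its reflections. Then $(\mathbb C^n/\Lambda,0)\cong(\mathbb C^n/\Lambda',0)$ for a small group $\Lambda'\cong\Lambda/W$. Two small groups have isomorphic quotient germs if and only if they are conjugate.

The *branch divisor* of a Galois cover $Y\to X$ is the union of the prime divisors of $X$ over which it ramifies. The cover is *quasi-étale* if its branch divisor is empty.

**(F2) Purity.** A Galois cover is étale over the complement of its branch divisor in $X_{\rm reg}$. In particular, the group of a quasi-étale Galois cover is a quotient of $\pi_1(X_{\rm reg})$.

**(F3) Fulton–Hansen** ([FH]; [La, §3.3]). Let $Y$ be an irreducible complete variety, $f\colon Y\to\mathbb P^N$ a morphism, and $C\subset\mathbb P^N$ an irreducible closed subvariety. If $\dim f(Y)+\dim C>N$, then $f^{-1}(C)$ is connected.

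A finite subgroup $G\subset \mathrm{SU}(2)$ is *of type $E$* if it is the preimage of $A_4$, $S_4$ or $A_5$ under $\mathrm{SU}(2)\to \mathrm{SO}(3)$. Its centre is $\{\pm1\}$. It contains a *binary tetrahedral group* $2T$, the preimage of a copy of $A_4$. The surface $\mathbb C^2/2T$ is the $E_6$ singularity $\{w^4+u^3+v^2=0\}$.

The group $2T$ acts irreducibly on $\mathbb C^2$. It is generated by its elements of order 6: their cubes equal $-1$, and their images are the 3-cycles, which generate $A_4$.

## 3. Transversal covers

Let $X$ be a normal threefold and $G\subset \mathrm{SU}(2)$ a nontrivial finite group. A closed curve $S\subset X$ is a *$G$-curve* if every $x\in S$ has an analytic neighbourhood
$$U\cong\Delta\times(B/G),\qquad x=(0,0),\qquad S\cap U=\Delta\times\{0\}.$$
Here $\Delta$ is a disc with coordinate $t$, and $B\subset\mathbb C^2$ is a ball centred at $0$. We call $U$ a *chart* at $x$.

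A Galois cover $\pi\colon Y\to X$ is *transversal to $S$* if every $x\in S$ has a chart in which the branch divisor is contained in $\{t=0\}$. Quasi-étale covers are transversal.

Let $\pi$ be transversal, with group $\Gamma$, and let $y\in\pi^{-1}(S)$. Choose such a chart $U$ at $x=\pi(y)$. Shrink it so that $y$ is the only point over $x$ in its connected component $U_y$ of $\pi^{-1}(U)$. By (F2), $\pi$ is étale over
$$U^\circ=(\Delta\smallsetminus0)\times\big((B\smallsetminus0)/G\big).$$
Since $Y$ is normal, the preimage of $U^\circ$ in $U_y$ is connected. It is a Galois covering of $U^\circ$ whose group is the stabilizer $\Gamma_y$. This gives a surjection
$$\rho_y\colon\pi_1(U^\circ)=\mathbb Z\times G\longrightarrow\Gamma_y,$$
defined up to conjugation. The subgroup $I_y=\rho_y(\mathbb Z)$ is central in $\Gamma_y$, and $K_y=\rho_y(G)$ is normal. So neither is affected by conjugation.

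**Lemma 3.1.**

1. *Every point of $U_y$ over $(\Delta\smallsetminus 0)\times\{0\}$ has stabilizer $K_y$.*
2. *Every point of $U_y$ over $\{0\}\times((B\smallsetminus 0)/G)$ has stabilizer $I_y$.*
3. *The subgroup $K_y\subset\Gamma$ is independent of the chart and is a locally constant function of $y\in\pi^{-1}(S)$. Moreover, $K_{\gamma y}=\gamma K_y\gamma^{-1}$ for $\gamma\in\Gamma$.*

*Proof.* Let $y'\in U_y$. Its stabilizer preserves $U_y$, so it lies in $\Gamma_y$. Let $U'\subset U$ be a small product neighbourhood of $\pi(y')$. By normality, the points over $\pi(y')$ correspond to the connected components of $\pi^{-1}(U'\cap U^\circ)$. Hence $\Gamma_{y'}$ is conjugate in $\Gamma_y$ to the image of $\pi_1(U'\cap U^\circ)$.

The image of this fundamental group in $\mathbb Z\times G$ is the factor $G$ in case (1), and the factor $\mathbb Z$ in case (2). This proves (1) and (2).

The map $\pi$ is open, so $\pi^{-1}(S)$ has no isolated points. By (1), $K_y$ is the common stabilizer of all points of $\pi^{-1}(S)$ in a small punctured neighbourhood of $y$. This description does not involve a chart, and it implies (3). ∎

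We call $K_y$ the *transversal group* at $y$. By its definition, it maps onto the transversal group of any intermediate Galois cover of $X$.

Now impose a global condition.

> $(\ast)$ There are a finite surjective morphism $q\colon X\to\mathbb P^3$ and an irreducible curve $C\subset\mathbb P^3$ such that $S=q^{-1}(C)$ as a set.

**Proposition 3.2.** *Let $S\subset X$ be a $G$-curve satisfying $(\ast)$, and let $\pi\colon Y\to X$ be a Galois cover transversal to $S$, with group $\Gamma$. Then all the transversal groups $K_y$ equal one normal subgroup $K\subset\Gamma$. Furthermore, $X$ has a quasi-étale Galois cover with transversal group $K/Z(K)$, where $Z(K)$ is the centre of $K$.*

*Proof.* The set $\pi^{-1}(S)=(q\pi)^{-1}(C)$ is connected by (F3). By Lemma 3.1(3), $K_y$ is a constant subgroup $K$, and $K$ is normal. Its centralizer $\Gamma_0$ in $\Gamma$ is therefore normal as well.

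Let $P\subset Y$ be a prime divisor whose inertia group $I_P$, the subgroup fixing $P$ pointwise, is nontrivial. The surface $q\pi(P)\subset\mathbb P^3$ meets $C$. Hence $P$ contains a point $y\in\pi^{-1}(S)$.

Since $\pi(P)$ lies in the branch divisor, $P\cap U_y$ lies over $\{t=0\}$. It contains points other than $y$, so Lemma 3.1(2) gives $I_P\subset I_y$. But $I_y$ centralizes $K_y=K$. Thus $I_P\subset\Gamma_0$.

So $\Gamma_0$ contains the inertia group of every prime divisor, and $Y/\Gamma_0\to X$ is quasi-étale. Its transversal group is $K/(K\cap\Gamma_0)=K/Z(K)$. ∎

## 4. Smooth covers are transversal

Write $1\oplus G\subset\mathrm{GL}_3(\mathbb C)$ for the group $G$ acting on $\mathbb C\oplus\mathbb C^2$, trivially on the first summand. This group is small.

**Lemma 4.1.** *Let $G$ be of type $E$, and let $\Lambda\subset\mathrm{GL}_2(\mathbb C)$ be finite. Suppose that*
$$(\mathbb C\times\mathbb C^2/\Lambda,0)\cong(\mathbb C\times\mathbb C^2/G,0).$$
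*Then $\Lambda$ is small, and $1\oplus\Lambda$ is conjugate to $1\oplus G$.*

*Proof.* Let $W\subset\Lambda$ be generated by the reflections, and let $\Lambda_{\rm sc}\subset\Lambda$ be the subgroup of scalars. By (F1), $\Lambda/W\cong G$. The image of $\Lambda_{\rm sc}$ in $G$ is central, so we get a surjection
$$\Lambda/\Lambda_{\rm sc}\longrightarrow G/\{\pm1\}\in\{A_4,S_4,A_5\}.$$

The source is a finite subgroup of $\mathrm{PGL}_2(\mathbb C)$, so it is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. Every proper quotient of such a group is cyclic or dihedral. The surjection is therefore an isomorphism, and $W\subset\Lambda_{\rm sc}$.

A reflection of $\mathbb C^2$ is not scalar, so $W=1$. The last assertion follows from (F1). ∎

**Proposition 4.2.** *Let $G$ be of type $E$, let $S\subset X$ be a $G$-curve, and let $\pi\colon Y\to X$ be a Galois cover. If $Y$ is smooth along $\pi^{-1}(S)$, then $\pi$ is transversal to $S$, and its transversal groups are isomorphic to $G$.*

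*Proof.* Fix $y\in\pi^{-1}(S)$ and put $x=\pi(y)$. Linearize the action of $\Gamma_y$, so that $(X,x)\cong(T/\Gamma_y,0)$ with $T=T_yY\cong\mathbb C^3$. Choose a $\Gamma_y$-invariant Hermitian inner product on $T$.

Let $\Sigma\subset T$ be the preimage of the singular locus of $T/\Gamma_y$. It is an algebraic set invariant under scaling. Its germ at $0$ is the preimage of $(S,x)$, so it has dimension one. Hence $\Sigma$ is a finite union of lines through $0$. Since the germ $(S,x)$ is irreducible, $\Gamma_y$ permutes these lines transitively.

*Step 1: the stabilizer of a line.* Let $\ell$ be one of the lines, and let $\Lambda\subset\Gamma_y$ be its pointwise stabilizer. This is the stabilizer of every nonzero vector of $\ell$. A small such vector maps to a point of $S$, where the germ of $X$ is $(\mathbb C\times\ell^\perp/\Lambda,0)$. By Lemma 4.1, the subgroup $\Lambda\subset\mathrm{GL}(T)$ is conjugate to $1\oplus G$.

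Fix a binary tetrahedral subgroup $\Lambda_0\subset\Lambda$. It acts trivially on $\ell$ and irreducibly on $\ell^\perp$. So $\ell$ is the only $\Lambda_0$-invariant line in $T$.

*Step 2: $\Sigma=\ell$.* For lines $m,m'$ spanned by unit vectors $v,v'$, put
$$c(m,m')=|\langle v,v'\rangle|.$$
Suppose that $\Sigma$ contains more than one line. Let $c<1$ be the largest value of $c(m,m')$ over pairs of distinct lines of $\Sigma$. By transitivity, $c=c(\ell,m)$ for some line $m\ne\ell$ of $\Sigma$.

Write a unit vector of $m$ as $v=v_0+v_1$, with $v_0\in\ell$ and $v_1\in\ell^\perp$. Then $|v_0|=c$.

Let $g\in\Lambda_0$ have order 6. Its eigenvalues on $\ell^\perp$ are $e^{\pm\pi i/3}$, which have real part $1/2$. Therefore
$$c(gm,m)\ \ge\ \operatorname{Re}\langle gv,v\rangle\ =\ |v_0|^2+\tfrac12|v_1|^2\ =\ \frac{1+c^2}{2}\ >\ c .$$
The line $gm$ lies in $\Sigma$, so the maximality of $c$ forces $gm=m$. The elements of order 6 generate $\Lambda_0$, so $m$ is $\Lambda_0$-invariant. This contradicts Step 1.

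*Step 3: the product structure.* By Step 2, $\Gamma_y$ preserves the decomposition $T=\ell\oplus\ell^\perp$. A reflection in $\Gamma_y$ acts trivially on one of the two summands. It cannot act trivially on $\ell$, because $\Lambda$ is small. So the subgroup $W\subset\Gamma_y$ generated by the reflections acts trivially on $\ell^\perp$.

Thus $W$ and $\Lambda$ commute, and $W\cap\Lambda=1$. By (F1) applied at $x$, we have $|\Gamma_y/W|=|G|=|\Lambda|$. Hence $\Gamma_y=W\times\Lambda$, and
$$T/\Gamma_y=(\ell/W)\times(\ell^\perp/\Lambda)\cong\mathbb C\times\mathbb C^2/G .$$

This gives a chart at $x$. The only possible reflection hyperplane is $\ell^\perp$, so the branch divisor is contained in its image $\{t=0\}$. Finally, $K_y=\Lambda\cong G$ by Lemma 3.1(1). ∎

Propositions 3.2 and 4.2 together give the obstruction.

**Theorem 4.3.** *Let $G$ be of type $E$, and let $S\subset X$ be a $G$-curve satisfying $(\ast)$. If $X$ has a Galois cover that is smooth along the preimage of $S$, then $X$ has a quasi-étale Galois cover with transversal group $G/\{\pm1\}$. In particular, $\pi_1(X_{\rm reg})$ is nonabelian.* ∎

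## 5. Proof of Theorem A

### 5.1. The quartic

View $\mathbb P^3$ as the space of binary cubics up to scaling. Let $C\subset\mathbb P^3$ be the twisted cubic of cubes of linear forms. Forgetting $w$ defines a finite surjective morphism $q\colon Q\to\mathbb P^3$. Put $S=q^{-1}(C)$, so that $(\ast)$ holds.

The group $\mathrm{SL}_2(\mathbb C)$ acts on binary cubics and preserves $D$. It therefore acts on $Q$, fixing the coordinate $w$.

**Lemma 5.1.** *The threefold $Q$ is covered by Zariski open sets isomorphic to $\mathbb A^1\times\mathbb A^2/2T$. Its singular locus is $S$, which is a $2T$-curve.*

*Proof.* On $\{a\ne0\}$, set $a=1$ and write
$$\xi^3+b\xi^2+c\xi+d=(\xi+t)^3+u(\xi+t)+v .$$
Then $(t,u,v)$ are coordinates on $\mathbb A^3$, and $D=-4u^3-27v^2$. So
$$Q\cap\{a\ne0\}=\mathbb A^1_t\times\{w^4+4u^3+27v^2=0\}\cong\mathbb A^1\times\mathbb A^2/2T .$$
In this open set, $S$ is given by $u=v=w=0$.

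Every nonzero cubic has an $\mathrm{SL}_2(\mathbb C)$-translate with $a\neq0$. Hence the translates of this open set cover $Q$. ∎

In particular, $Q$ is normal. As a hypersurface it is connected, so it is irreducible.

**Lemma 5.2.** *The group $\pi_1(Q_{\rm reg})$ is cyclic, of order dividing 3.*

*Proof.* The open set $Q^\circ=Q\cap\{w\ne0\}$ is the affine variety $\{D=1\}\subset\mathbb A^4$.

An element of $\mathrm{GL}_2(\mathbb C)$ fixing $\xi^3+\eta^3$ preserves its Hessian $\xi\eta$ up to a scalar. So it is a diagonal or antidiagonal matrix whose nonzero entries are cube roots of unity. The antidiagonal ones do not have determinant 1. Thus the stabilizer of $\xi^3+\eta^3$ in $\mathrm{SL}_2(\mathbb C)$ has order 3.

All cubics with distinct roots are $\mathrm{GL}_2(\mathbb C)$-equivalent. So every point of $Q^\circ$ has a stabilizer of order 3 in $\mathrm{SL}_2(\mathbb C)$. Every orbit is then open in the irreducible threefold $Q^\circ$, and there is only one orbit:
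$$Q^\circ\cong\mathrm{SL}_2(\mathbb C)/\mu_3 .$$

Since $\mathrm{SL}_2(\mathbb C)$ is simply connected, $\pi_1(Q^\circ)=\mathbb Z/3$. This group surjects onto $\pi_1(Q_{\rm reg})$, because $Q^\circ$ is a dense Zariski open subset of the smooth variety $Q_{\rm reg}$. ∎

Theorem 4.3 and these two lemmas show that **$Q$ is not a global quotient**. For the other examples we need the following stronger statement.

**Lemma 5.3.** *Every Galois cover of $Q$ that is transversal to $S$ has abelian transversal group.*

*Proof.* Let $K$ be the transversal group. By Proposition 3.2 and (F2), $K/Z(K)$ is a subgroup of a quotient of $\pi_1(Q_{\rm reg})$. So $K/Z(K)$ is cyclic, which implies that $K$ is abelian. ∎

### 5.2. The threefolds $Q_k$

Let $p\colon Q_k\to Q$ be the cyclic cover that forgets $z$. Put $S_k=p^{-1}(S)$ and $H=\{h_k=0\}\subset Q$. The map $p$ is étale away from $H$.

By Bertini's theorem, $H\cap Q_{\rm reg}$ is smooth and $h_k$ has simple zeros on $C$. So $Q_k$ is smooth outside $S_k$.

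Consider a chart at a point of $S\cap H$. A local equation $h$ of $H$ lifts to a $2T$-invariant function on $\Delta\times B$, with $\partial h/\partial t\ne0$ at the origin. Replacing $t$ by $h$ is an equivariant change of coordinates. In the new chart, $H=\{t=0\}$ and $p$ is given by $z^k=t$.

It follows that $S_k$ is a $2T$-curve and is the singular locus of $Q_k$. The complete intersection $Q_k$ is connected and normal, hence irreducible. Condition $(\ast)$ holds with the morphism $qp$.

Suppose that $Q_k$ is a global quotient. By Theorem 4.3, it has a quasi-étale Galois cover $Y_1\to Q_k$ with transversal group $A_4$. Let $Y\to Q$ be the normalization of $Q$ in the Galois closure of $\mathbb C(Y_1)/\mathbb C(Q)$.

Because $p$ is Galois, each conjugate of $\mathbb C(Y_1)$ over $\mathbb C(Q)$ is an extension of $\mathbb C(Q_k)$ that is unramified over every prime divisor of $Q_k$. The same is true of their compositum. So $Y\to Q_k$ is quasi-étale, and the branch divisor of $Y\to Q$ is contained in $H$. By the charts above, $Y\to Q$ is transversal to $S$.

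Over a point of $S\smallsetminus H$, the map $p$ is a local isomorphism. Hence $Y\to Q$ and $Y\to Q_k$ have the same transversal group. This group surjects onto $A_4$, contradicting Lemma 5.3. So $Q_k$ is not a global quotient.

### 5.3. Products

Let $Z$ be smooth, and let $Y\to Q_k\times Z$ be a Galois cover with group $\Gamma$. We claim that $\operatorname{Sing}Y$ dominates $Z$.

If not, generic smoothness shows that a general fibre $Y_z$ of $Y\to Z$ is smooth. In characteristic zero, taking $\Gamma$-invariants commutes with base change, so $Y_z/\Gamma=Q_k$. Then $Q_k$ is the quotient of a connected component of $Y_z$ by its stabilizer. This contradicts §5.2, and Theorem A is proved. ∎

In particular, every Galois cover of $Q\times\mathbb P^{n-3}$ has a singular locus of dimension at least $n-3$.

## 6. Proof of Theorem B and Corollary C

We build a family of even-dimensional hypersurfaces over $X$, and take the cover that trivializes their middle cohomology modulo 3. We use three more classical facts. Let $N\ge3$ be odd.

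**(F4) Minkowski.** A finite subgroup of $\mathrm{GL}_r(\mathbb Z)$ injects into $\mathrm{GL}_r(\mathbb F_3)$.

**(F5) Arnold** ([Ar]; [AGV, vol. I, §15]). A hypersurface singularity in $(\mathbb C^N,0)$ with Milnor number $\mu\le6$ is simple, that is, of type $A$, $D$ or $E$. It is determined by its 7-jet. Let $J=\mathcal O_{\mathbb C^N,0}/\mathfrak m^8$ be the space of 7-jets. For $1\le\mu\le6$, the jets in $\mathfrak m^2$ with Milnor number $\mu$ form a constructible set $J_\mu$ of codimension $N+\mu$ in $J$. The remaining jets in $\mathfrak m^2$ form a set $J_7$ of codimension $N+7$.

**(F6) Arnold, Brieskorn** ([Ar]; [Br]; [AGV, vol. II, §3]). Consider a simple singularity in $N$ variables, with Weyl group $W$ and complex reflection representation $\mathfrak h$. The base of its miniversal deformation is $(\mathfrak h/W,0)$, and the discriminant is the branch locus of $\mathfrak h\to\mathfrak h/W$. The Milnor lattice is the root lattice, up to sign. The monodromy on this lattice has image $W$, and its kernel defines the covering $\mathfrak h\to\mathfrak h/W$ over the complement of the discriminant.

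### 6.1. The universal hypersurface

Let $V_m$ be the vector space of forms of degree $m$ on $\mathbb P^N$. Write $Z_f$ for the zero scheme of $f\in V_m$. Take $m>N+1$ so large that $V_m$ surjects onto the product of the spaces of 7-jets at any seven distinct points.

Let $V_m^\circ$ be the set of forms defining smooth hypersurfaces. For $f\in V_m^\circ$, the group $H^{N-1}(Z_f,\mathbb Z)$ is free, say of rank $r$. The bases of its reduction modulo 3 form a finite étale $\mathrm{GL}_r(\mathbb F_3)$-torsor over $V_m^\circ$. We call it the *level cover*. It is algebraic by the Riemann existence theorem.

**Lemma 6.1.** *There is a $\mathrm{GL}_{N+1}$-invariant Zariski open set $\Omega_m\supset V_m^\circ$, with complement of codimension at least 7 in $V_m$, such that the normalization of $\Omega_m$ in the level cover is smooth.*

*Proof.* Call $f$ *bad* unless $Z_f$ is a hypersurface with finitely many singular points whose Milnor numbers sum to at most 6.

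If $f$ is bad, there are distinct points $p_1,\dots,p_j$, with $j\le7$, such that the jet of $f$ at $p_i$ lies in $J_{\mu_i}$ and $\sum\mu_i\ge7$. For fixed points, this condition has codimension $Nj+\sum\mu_i$, by (F5) and the choice of $m$. The points vary in a family of dimension $Nj$. So the Zariski closure of the bad set has codimension at least 7. Let $\Omega_m$ be its complement.

Let $f\in\Omega_m$. The singular points of $Z_f$ are simple. Let $W$ be the product of their Weyl groups, and $\mathfrak h$ the sum of their reflection representations. The classifying map
$$(V_m,f)\longrightarrow(\mathfrak h/W,0)$$
to the product of the miniversal bases is a submersion. Indeed, its differential is the map from $V_m$ to the sum of the Tjurina algebras, and these algebras are quotients of the spaces of 7-jets. Near $f$, the complement of $V_m^\circ$ is the preimage of the discriminant.

Let $f'\in V_m^\circ$ be near $f$, and let $R$ be the orthogonal sum of the Milnor lattices. The lattice $R$ is nondegenerate, so it embeds in the middle homology of $Z_{f'}$. By Poincaré duality,
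$$H^{N-1}(Z_{f'},\mathbb Q)=R_{\mathbb Q}\oplus R_{\mathbb Q}^\perp .$$
By the Picard–Lefschetz formula, the local monodromy at $f$ acts trivially on $R_{\mathbb Q}^\perp$. So it has the same kernel on $H^{N-1}(Z_{f'},\mathbb Z)$ as on $R$, and its image is the finite group $W$. By (F4), reduction modulo 3 does not change the kernel.

By (F6), the normalization in the level cover is therefore, near $f$, a disjoint union of copies of $V_m\times_{\mathfrak h/W}\mathfrak h$. This space is smooth because the classifying map is a submersion. ∎

### 6.2. Proof of Theorem B

Choose a finite set $F\subset X$ that meets every irreducible component of $\operatorname{Sing}X$. Choose an odd $N\ge\max\{n,3\}$. Take $m$ as in §6.1, and divisible by the orders of the small local groups at the points of $F$.

On $X_{\rm reg}$, consider the vector bundle
$$E=T_{X_{\rm reg}}\oplus\mathcal O^{\oplus(N+1-n)}.$$
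It has rank $N+1$ and at least one trivial summand. Let $\mathcal F$ be the coherent reflexive sheaf on $X$ extending $\operatorname{Sym}^mE^*$. Since $X$ is quasi-projective, there are a line bundle $L$ and a finite-dimensional space
$$M\subset H^0(X,\mathcal F\otimes L)$$
that generates $\mathcal F\otimes L$.

*Construction over the smooth locus.* A pair $(x,s)\in X_{\rm reg}\times M$ gives a form of degree $m$ on $E_x$, with values in $L_x$. Its zero scheme lies in the projective space $\mathbb P(E_x)$ of lines in $E_x$.

Trivializing $E$ and $L$ on an open set $U\subset X_{\rm reg}$ gives a morphism $U\times M\to V_m$. It is smooth because $M$ generates. The preimages of $V_m^\circ$ and $\Omega_m$ do not depend on the trivializations. They define open sets
$$\Omega^\circ\subset\Omega\subset X_{\rm reg}\times M,$$
and the complement of $\Omega$ has codimension at least 7.

The family of smooth hypersurfaces over $\Omega^\circ$ has a level cover $P^\circ\to\Omega^\circ$. Let $P$ be the normalization of $\Omega$ in $P^\circ$. Normalization commutes with smooth base change, so $P$ is smooth by Lemma 6.1.

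Fix a general $s\in M$, and denote fibres over $s$ by a subscript. Then:

- $\Omega_s^\circ$ is nonempty;
- $X_{\rm reg}\smallsetminus\Omega_s$ has dimension at most $n-7$;
- $P_s$ is smooth of pure dimension $n$, by generic smoothness.

Since $P_s$ is finite over $\Omega_s$, it is the normalization of $\Omega_s$ in the torsor $P_s^\circ$. Let $Y'$ be the normalization of $X$ in $P^\circ_s$. Then
$$Y'/\mathrm{GL}_r(\mathbb F_3)=X,$$
and $Y'$ is smooth over $\Omega_s$.

*Smoothness over $F$.* Let $x\in F$. Write a neighbourhood of $x$ as $B/G$, where $B\subset\mathbb C^n$ is a ball and $G\subset \mathrm U(n)$ is small. Trivialize $L$ on it. Let $B^\circ\subset B$ be the preimage of $X_{\rm reg}$. Its complement has codimension at least 2, and $G$ acts freely on it.

The pullback of $E$ to $B^\circ$ is $B^\circ\times E_0$, where
$$E_0=\mathbb C^n\oplus\mathbb C^{N+1-n}$$
and $G$ acts trivially on the second summand. By Hartogs' theorem, the holomorphic sections of $\mathcal F$ on $B/G$ are the $G$-equivariant holomorphic maps $B\to\operatorname{Sym}^mE_0^*$. These include the constant maps with invariant value. Since $M$ generates, evaluation at $0$ is a surjection
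$$M\longrightarrow(\operatorname{Sym}^mE_0^*)^G .$$

The invariant forms have no base point on $\mathbb P(E_0)$. Indeed, given a point, choose a linear form $\lambda$ that vanishes nowhere on its orbit, and take $\prod_{g\in G}(g\lambda)^{m/|G|}$. By Bertini's theorem, our general $s$ therefore defines a smooth $G$-invariant hypersurface $Z_0\subset\mathbb P(E_0)$ over $0\in B$.

After shrinking $B$, the section $s$ defines a smooth $G$-equivariant family of hypersurfaces over $B$. Its cohomology is a constant local system on $B$. Hence the monodromy over $B^\circ/G$ is the natural action of $G$ on $H^{N-1}(Z_0,\mathbb Z)$.

This action is faithful. By the residue isomorphism, $H^{N-1}(Z_0,\mathbb C)$ contains the representation
$$H^0(Z_0,\omega_{Z_0})\cong\operatorname{Sym}^{m-N-1}E_0^*\otimes\det E_0^* .$$
An element acting trivially here acts by a scalar on $\operatorname{Sym}^{m-N-1}E_0^*$. Since $m>N+1$, it acts by a scalar on $E_0$. That scalar is 1, because $E_0$ has a trivial summand.

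By (F4), $G$ also acts faithfully on cohomology modulo 3, so it acts freely on the set of bases. Thus, over $B^\circ/G$, the torsor $P_s^\circ$ is a disjoint union of copies of $B^\circ$. It follows that, over $B/G$, the normalization $Y'$ is a disjoint union of copies of $B$. So $Y'$ is smooth over $x$.

*Conclusion.* The image of $\operatorname{Sing}Y'$ in $X$ is closed and misses $\Omega_s\cup F$. Its intersection with $X_{\rm reg}$ has dimension at most $n-7$. Its intersection with $\operatorname{Sing}X$ contains no irreducible component of $\operatorname{Sing}X$. A connected component $Y$ of $Y'$, with its stabilizer as Galois group, is the required cover. ∎

### 6.3. Proof of Corollary C

For $n\ge3$, the variety $Q\times\mathbb P^{n-3}$ is a counterexample by Theorem A. For $n\le1$, varieties with quotient singularities are smooth. For $n=2$ the singularities are isolated, so by Theorem B it suffices to recall why $X$ is quasi-projective.

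Compactify $X$, normalize, and resolve the singular points outside $X$. This reduces us to a complete surface with quotient singularities. Such a surface is $\mathbb Q$-factorial.

Let $f\colon\widetilde X\to X$ be a resolution. The smooth complete surface $\widetilde X$ has an ample divisor $A$. By the negativity lemma, $f^*f_*A=A+A'$ with $A'$ effective and exceptional. For a curve $C\subset X$ with strict transform $\widetilde C$, we get
$$f_*A\cdot C=(A+A')\cdot\widetilde C>0,\qquad (f_*A)^2=(A+A')\cdot A>0 .$$
So $f_*A$ is ample by the Nakai–Moishezon criterion. ∎

**Remark.** These results do not decide the variants of Fulton's question for isolated singularities in dimension at least 7, for abelian quotient singularities in general, or in positive characteristic.
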